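\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\TT{\mathbb T}
\newcommand\bT{\mathbf T}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fE{\mathfrak E}
\newcommand\cN{\mathcal N}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\Conf{\mathrm{Conf}}
\newcommand\Hur{\mathrm{Hur}}
\newcommand\geom{\mathrm{geom}}
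\newcommand\eps{\varepsilon}

\title{Drinfeld modular curves and the distribution of Eisenstein Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 11F33; Secondary 11G09, 11G18, 20F36}
\keywords{Eisenstein ideal, Drinfeld modular curves, Hurwitz spaces, braid groups}

\begin{abstract}
Let $\fp$ be a prime of $\FF_q[T]$, and $\bT_\fp$ the completion of the
Hecke algebra of the Drinfeld modular curve $X_0(\fp)$ at an Eisenstein
prime $\ell$. We show that, as $\fp$ varies, $\bT_\fp$ is distributed
like the quotient of $\ZZ_\ell[[x]]$ by a random power series. This
holds to any prescribed precision, for every fixed $q$ which is large
enough and has order at least $4$ modulo $\ell$. In particular $\bT_\fp$
has rank $r$ with probability $(\ell-1)/\ell^r$. This answers for
$\FF_q(T)$ Mazur's question on the rank and Newton polygon of the
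Eisenstein Hecke algebra, in the statistical form proposed by Wake and
Wang-Erickson. We also give an explicit equation for $\bT_\fp$, and
deduce that its rank is unbounded, with no condition on the size of $q$.
\end{abstract}
\maketitle

\subsection*{Introduction}

Let $N$ be a prime, $\ell\ge5$ a prime dividing $N-1$, and $\bT_N$ the
completion of the Hecke algebra of $J_0(N)$ at the Eisenstein maximal
ideal above $\ell$. In \cite[p.~140]{Maz77} Mazur asks what can be said
in general about the $\ZZ_\ell$-rank of $\bT_N$ and about its Newton
polygon. This paper has two purposes. The first is to find an explicit
equation for the corresponding algebra attached to a Drinfeld modular
curve of prime level. The second is to use that equation to determine
how the algebra itself, and hence its rank and Newton polygon, are
distributed as the level varies.

Our starting point is the work of Jordan, Ribet and Scholl
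\cite[\S\S2.2--2.3]{JRS} on the generalized Jacobian of $X_0(N)$ with
modulus $(0)+(\infty)$. They show that the component group of its
N\'eron model at $N$ is infinite cyclic and Eisenstein, and that the
Hecke operators act on the character group through the Brandt matrices.
The Eisenstein completion of this character group has rank
$1+\rank\bT_N$. So Mazur's question asks how much of the generalized
Jacobian is congruent to the Eisenstein series.

We begin by recalling some of what is known over $\QQ$.
\begin{enumerate}[i)]
\item $\bT_N\simeq\ZZ_\ell[[x]]/(F)$, where $x$ generates the Eisenstein
  ideal and $F(0)$ has the same valuation as $N-1$ \cite{Maz77}.
\item The rank is $1$ if and only if $\prod_{i\le (N-1)/2}i^i$ is not an
  $\ell$-th power modulo $N$ \cite{Mer96}. There is a similar criterion
  for rank $2$ \cite{Lec21}, whose natural extension to higher ranks is
  false \cite{WWE20,LMP26}.
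\item The Eisenstein Hecke algebra can be described by Galois deformation
  theory \cite{CE05}, and its rank and Newton polygon are determined by
  a sequence of Massey products \cite{WWE20}.
\end{enumerate}
Wake and Wang-Erickson \cite[\S1.7]{WWE20} ask whether these Massey
products are uniformly random as $N$ varies. If so, the rank would equal
$r$ with probability $(\ell-1)/\ell^r$.

Now let $\fp$ be a prime of $\FF_q[T]$ of degree $d$, and $\ell$ a prime
not dividing $q(q^2-1)$. Then $\ell$ is an Eisenstein prime for
$X_0(\fp)$ when $t=v_\ell(q^d-1)$ is positive, and we write $\bT_\fp$
for the corresponding completion of the Hecke algebra. We prove the
following. In (ii)--(iv) we assume that $q$ has order at least $4$
modulo $\ell$, and probabilities are limits as $d\to\infty$ with $q$
fixed.
\begin{enumerate}[i)]
\item $\bT_\fp\simeq\ZZ_\ell[[x]]/(F_\fp)$ for an explicit power series
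  $F_\fp$ (Theorem \ref{thm:equation}). For each $q$ and $\ell$, the rank
  of $\bT_\fp$ is unbounded (Corollary \ref{cor:unbounded}).
\item Let $k\ge1$ and $q\ge\ell^{64\ell k^3}$. Modulo the $k$-th power of
  its maximal ideal, $\bT_\fp$ is distributed like
  \[
    \ZZ_\ell[[x]]/(\ell^t+a_1x+a_2x^2+\cdots),
  \]
  where the $a_i$ are independent and uniform in $\ZZ_\ell$. The error
  term saves a power of $q^d$ (Theorem \ref{thm:main}).
\item For every $r\ge1$, if $q$ is large in terms of $\ell$ and $r$, then
  $\bT_\fp$ has rank $r$ with probability exactly $(\ell-1)/\ell^r$.
  Each Newton polygon likewise has the predicted probability (Corollary
  \ref{cor:rank}).
\item Every reduced algebra $\ZZ_\ell[x]/(P)$, with $P$ distinguished and
  $v_\ell(P(0))=t$, is isomorphic to $\bT_\fp$ with positive probability,
  if $q$ is large in terms of $P$ (Corollary \ref{cor:occurs}).
\end{enumerate}
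We do not settle the question over $\QQ$, since the proof of (ii) is
topological. Also, the lower bound on $q$ grows with the precision, so
we do not obtain the probabilities of all ranks for a single $q$.

The paper is arranged as follows. Section 1 contains the topology. In
\S\S\ref{sec:prelim}--\ref{sec:vanishing} we prove a vanishing theorem
for the homology of pure braid groups. The central computation is in
\S\ref{sec:nilpotent}. There we construct, for each $r$, a braid on
$r+1$ strands which in effect changes the coefficient of $x^r$ in
$F_\fp$ and leaves the earlier ones alone. In \S\ref{sec:hurwitz} the
two are combined to count points on Hurwitz schemes whose branch divisor
is prime. In Section 2 we find the equation for $\bT_\fp$, identify
these point counts with its moments, and deduce the results above.

We end with the earlier work on which we draw. The theory of the
Eisenstein ideal for $X_0(\fp)$, including its index and local
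principality, is due to P\'al \cite{Pal05,Pal07}. Our derivation of the
equation adapts Ribet's lattice argument \cite{Rib76} and the
rigidification by inertia of Calegari and Emerton \cite{CE05}. Its last
step is an elementary case of Wiles's numerical criterion. Counting by
means of the homology of Hurwitz spaces is the method of Ellenberg,
Venkatesh and Westerland \cite{EVW16}, developed further by Landesman
and Levy \cite{LL24}. Abelian covers of Hurwitz spaces also appear in
work of Sawin and Wood \cite{SW26}.

Closest to Section 1 is the paper of Ellenberg and Shusterman
\cite{ES26}, who count Galois extensions of $\FF_q(T)$ ramified at a
single place. They show that if the braid coinvariants of $V^{\otimes
n}$ vanish for large $n$, then the homology vanishes in a linear range.
Ma \cite{Ma26} has sharpened this and considered several colours.
Theorem \ref{thm:vanishing} is a variant of their principle, suited to a
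situation in which the coinvariants do not vanish for configurations of
one colour. We prove it by a surgery argument of the kind used in
\cite{BFMWZ,SkW21}.

\subsection*{Notation}

Throughout, $\ell\ge5$ is a prime, $R=\ZZ_\ell[[x]]$ and
$\fm=(\ell,x)$. The letter $A$ denotes a nonzero finite quotient of $R$,
and $\fm_A$ its maximal ideal. We let $q$ be a prime power prime to
$\ell$, and put $D=\diag(q,1)\in\GL_2(\ZZ_\ell)$. Primes of $\FF_q[T]$
are identified with monic irreducible polynomials. We write $P_n$ for
the pure braid group on $n$ strands, and set
\[
  X(b)=\begin{pmatrix}-b&1\\-b^2&b\end{pmatrix},
  \qquad\text{so that}\quad X(b)^2=0,\quad DX(b)D^{-1}=qX(b/q).
\]

\section{Braid groups and unipotent monodromy}

\subsection{Preliminaries}
\label{sec:prelim}

Let $\Gamma$ be a group. A \emph{Yetter--Drinfeld module} over $\Gamma$
is a complex representation $M$ of $\Gamma$ with a grading
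$M=\bigoplus_{g\in\Gamma}M_g$ such that $hM_g=M_{hgh^{-1}}$. These
modules form a braided abelian category, with braiding
\[
  v\otimes v'\mapsto gv'\otimes v\qquad(v\in M_g).
\]
So $P_n$ acts on a product $M=M_1\otimes\dots\otimes M_n$ by
automorphisms in this category, functorially in each factor, and each
$H_j(P_n,M)$ is again a Yetter--Drinfeld module. Conjugation by a braid
shows that, up to isomorphism, this homology does not depend on the
order of the factors.

We regard $P_n$ as the pure mapping class group of a closed disc with
marked points $1,\dots,n$ placed along a line; see \cite{FM12} for the
standard facts used here and in \S\ref{sec:discs}. A \emph{block} is a
set of at least two marked points. If a block $B$ is an interval, we
write $P_B$ for the pure braid group on its points, and
$M_B=\bigotimes_{i\in B}M_i$.

Let $(B_i)_{i\in J}$ be disjoint blocks which are intervals, and enclose
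them in disjoint round discs. The subgroup of $P_n$ which preserves the
isotopy class of each of these discs is
\begin{equation}\label{eq:stab}
  S_J=P_{n'}\times\prod_{i\in J}P_{B_i},\qquad
  n'=n-\sum_{i\in J}(\#B_i-1),
\end{equation}
where $P_{n'}$ moves each disc as a single strand. Let $M'$ be the
product of those $M_i$ whose index lies in none of these blocks. By the
K\"unneth formula and the functoriality of the braiding, the
Hochschild--Serre spectral sequence for $H_*(S_J,M)$ has
\begin{equation}\label{eq:HS}
  E^2_{s,e}=\bigoplus_{\sum e_i=e}
  H_s\Bigl(P_{n'},\ M'\otimes\bigotimes_{i\in J}H_{e_i}(P_{B_i},M_{B_i})\Bigr).
\end{equation}

\subsection{Complexes of discs}
\label{sec:discs}

Fix disjoint blocks $B_1,\dots,B_m$. A \emph{disc of type $i$} is a
smoothly embedded closed disc in the interior of the ambient disc, which
contains $B_i$ in its interior and contains no other marked point. Let
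$\widehat K$ be the simplicial complex whose vertices are the discs of
all types, and whose simplices are the sets of pairwise disjoint discs.
Let $K$ be its image when discs are replaced by their isotopy classes
relative to the marked points. The vertices of a simplex have distinct
types.

\begin{lem}\label{lem:acyclic}
If $j\ge-1$ and $m\ge2j+3$, then $\widetilde H_j(K,\ZZ)=0$.
\end{lem}

\begin{proof}
We use induction on $j$, for all $n$ and all families of blocks at once.
For $j=-1$ the assertion is that $K$ is nonempty. Let $j\ge0$. The
induction hypothesis has the following consequence.
\begin{itemize}
\item[$(*)$] Let $U$ be an embedded closed disc meeting at most two of
  the blocks, and $z_1$ a reduced $(j-1)$-cycle of $\widehat K$ whose
  vertices are disjoint from $U$. Then the image of $z_1$ in $K$ is the
  boundary of a chain $y$ whose simplices are represented by discs
  disjoint from $U$.
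\end{itemize}
To see this, collapse $U$ to a marked point. At least
$m-2\ge2(j-1)+3$ blocks remain, so $z_1$ bounds in the complex belonging
to the collapsed disc, and that complex maps to $K$.

Give the punctured disc a hyperbolic metric. Representing each class by
the disc with geodesic boundary defines a simplicial section
$K\to\widehat K$. So every reduced $j$-cycle of $K$ lifts to a cycle $z$
of $\widehat K$. For a vertex $V$ of $z$ we may write $z=V*z_1+z_2$,
where $z_1$ and $z_2$ do not involve $V$. Then $z_1$ is a reduced cycle
whose vertices are disjoint from $V$.

Suppose that $V$ has type $m$, and apply $(*)$ with $U=V$. In $K$, the
cycle $z$ is homologous to $y+z_2$, and $y$ has no vertex of type $m$.
Repeating this, we may assume that $z$ has no vertex of type $m$.

Choose an embedded arc $\alpha$ which passes through all the points of
$B_m$, has its ends in $B_m$, meets no other marked point, and is
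transverse to the boundaries of the vertices of $z$. We use a second
induction, on the number of intersections of $\alpha$ with these
boundaries. If there are none, then a thin neighbourhood of $\alpha$ is
a disc of type $m$ disjoint from all the vertices of $z$, and so $z$ is
a boundary.

Otherwise, let $\alpha_0$ be the initial segment of $\alpha$ up to the
first point which lies in a vertex of $z$, and let $V$ be such a vertex.
Every vertex of $z_1$ is disjoint from $V\cup\alpha_0$, and hence from a
thin disc neighbourhood $U$ of $V\cup\alpha_0$. The disc $U$ meets just
two blocks. The first component of $\alpha\cap V$ is a chord of $V$
containing no marked point. Remove from $V$ a thin strip along this
chord. Rejoin the two pieces by a thin band in $U$ which runs down one
side of $\alpha_0$, round its initial point, and back up the other side.
The result is a disc $V'\subset U$, of the same type as $V$, whose
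boundary meets $\alpha$ two fewer times.

Now $z'=V'*z_1+z_2$ is a cycle of $\widehat K$. With $y$ as in $(*)$, we
have $z'-z=\partial(V*y-V'*y)$ in $K$. By the second induction $z'$
bounds in $K$, and therefore so does $z$.
\end{proof}

\subsection{A vanishing theorem}
\label{sec:vanishing}

\begin{thm}\label{thm:vanishing}
Let $M=M_1\otimes\dots\otimes M_n$ be a product of Yetter--Drinfeld
modules. Suppose that $B_1,\dots,B_m$ are disjoint blocks which are
intervals, and that $H_0(P_{B_i},M_{B_i})=0$ for every $i$. Then
$H_j(P_n,M)=0$ for $j<m/2$.
\end{thm}

\begin{proof}
We use induction on $m$, the case $m=0$ being empty. Let $j<m/2$. By
Lemma \ref{lem:acyclic} the reduced homology of $K$ vanishes in degrees
less than $j$. So the map from equivariant homology
$H_j^{P_n}(K,M)\to H_j(P_n,M)$ is surjective.

The group $P_n$ preserves types, and acts transitively on the simplices
with a given set of types $J$. The stabiliser of such a simplex is
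conjugate to the group $S_J$ of \eqref{eq:stab}. Hence there is a
spectral sequence
\[
  E^1_{a,e}=\bigoplus_{\#J=a+1}H_e(S_J,M)\Longrightarrow H^{P_n}_{a+e}(K,M).
\]
It is therefore enough to show that $H_e(S_J,M)=0$ for $e<m/2$ and
$J\ne\emptyset$. In a nonzero summand of \eqref{eq:HS}, every $e_i$ is
at least $1$, by hypothesis. Also $s\ge(m-\#J)/2$, by the induction
hypothesis applied to the blocks $B_i$ with $i\notin J$. So the total
degree of the summand is at least $\#J+(m-\#J)/2\ge m/2$.
\end{proof}

\subsection{Braids acting on nilpotent matrices}
\label{sec:nilpotent}

Let $G_A$ be the set $M_2(A)$ with the group law $X\circ Y=X+Y+xXY$. It
is a finite $\ell$-group, and $X\mapsto1+xX$ is a homomorphism from
$G_A$ onto a subgroup $\Gamma$ of $\GL_2(A)$. The conjugate of $Y$ by
$X$ in $G_A$ is $(1+xX)Y(1+xX)^{-1}$. If $X^2=0$, the $n$-th power of
$X$ in $G_A$ is $nX$. The braid group acts on tuples of elements of
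$G_A$ by the Hurwitz moves
\begin{equation}\label{eq:move}
  (X,Y)\mapsto\bigl((1+xX)Y(1+xX)^{-1},\,X\bigr).
\end{equation}

For $b\in\FF_\ell^\times$, let $\cN_b(A)$ be the set of $X\in M_2(A)$
with $\tr X=\det X=0$ and $X\equiv X(b)$ modulo $\fm_A$. We call $b$ the
\emph{colour} of $X$. The set $\cN_b(A)$ is stable under conjugation in
$G_A$. Its elements can be written uniquely as
\begin{equation}\label{eq:param}
  X_{y,u}=\begin{pmatrix}-y&uy\\-y/u&y\end{pmatrix}
  =y\cdot\diag(u,1)\,X(1)\,\diag(u,1)^{-1},
\end{equation}
where $y,u\in A^\times$ satisfy $y\equiv b$ and $uy\equiv1$ modulo
$\fm_A$.

\begin{lem}\label{lem:braid}
Let $r\ge1$, and let $C\subset\FF_\ell^\times$ have at least four
elements. There exist $b_0,\dots,b_r\in C$, a braid $\beta\in P_{r+1}$,
and matrix-valued polynomials $Z_i(X_0,\dots,X_r)$ over $\ZZ_\ell$, with
the following properties.
\begin{enumerate}[\upshape (a)]
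\item If $x^{r+1}=0$ in $A$, then $\beta$ acts on tuples of traceless
  elements of $G_A$ by $X_i\mapsto X_i+x^rZ_i(X_0,\dots,X_r)$.
\item At the point $X_i=X(b_i)$, the element
  $\sum_i(Z_i)_{21}/(X_i)_{21}$ of $\FF_\ell$ is nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
Formula \eqref{eq:move} defines an action of $P_{r+1}$ on the affine
space $\mathfrak{sl}_2^{r+1}$ over $\ZZ_\ell[x]/(x^{r+1})$, which is
trivial modulo $x$. For a polynomial $Q$ on $\mathfrak{sl}_2^{r+1}$, let
$\nabla_iQ$ be its $i$-th gradient with respect to the trace form, and
let $\partial_Q$ be the vector field
\[
  X_i\mapsto[\nabla_iQ,X_i].
\]
This is the Hamiltonian vector field of $Q$ for the usual Poisson
structure, so $[\partial_Q,\partial_{Q'}]=\pm\partial_{Q''}$ with
$Q''=\partial_Q(Q')$.

The square of the move \eqref{eq:move} conjugates both $X$ and $Y$ by
$(1+xX)(1+xY)$. The standard generator $A_{0i}$ of $P_{r+1}$ is
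conjugate to such a square, and modulo $x$ every braid acts by a
permutation. So $A_{0i}$ acts as $1+x\partial_{\tr(X_0X_i)}$ modulo
$x^2$. If two automorphisms have leading terms $1+x^a\partial$ and
$1+x^{a'}\partial'$, then their commutator is congruent to
$1\pm x^{a+a'}[\partial,\partial']$ modulo $x^{a+a'+1}$. Moreover, if
$Y$ does not involve $X_0$ or $X_i$, then
\[
  \partial_{\tr(X_0X_i)}\tr(X_0Y)=\tr([X_i,X_0]Y)=-\tr(X_0[X_i,Y]).
\]
It follows that $[A_{01},[A_{02},\dots,A_{0r}]\dots]$ acts as
$1\pm x^r\partial_Q$, where
\[
  Q=\tr(X_0Y),\qquad Y=[X_1,[X_2,\dots,X_r]\dots].
\]
(For $r=1$ the braid is $A_{01}$ and $Y=X_1$.) Taking for $\beta$ this
braid or its inverse gives (a), with $Z_i=[\nabla_iQ,X_i]$.

For $X=X(b)$ and
$Z=\left(\begin{smallmatrix}z_1&z_2\\z_3&-z_1\end{smallmatrix}\right)$
we have
\[
  [Z,X]_{21}=2b^2z_1-2bz_3,\quad [Z,X]_{12}=2z_1+2bz_2,\quad
  \tr(ZX)=-2bz_1-b^2z_2+z_3,
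\]
and therefore
\[
  [Z,X]_{21}/X_{21}=[Z,X]_{12}+2\tr(ZX)/b.
\]
Since $Q$ is invariant under simultaneous conjugation,
$\sum_i[\nabla_iQ,X_i]=0$. Since it is linear in each variable,
$\tr(\nabla_iQ\cdot X_i)=Q$. So the sum in (b) equals
\begin{equation}\label{eq:shift}
  2\,Q\bigl(X(b_0),\dots,X(b_r)\bigr)\sum_{i=0}^r b_i^{-1}.
\end{equation}

It remains to choose the colours. The centraliser of a nonzero element
of $\mathfrak{sl}_2(\FF_\ell)$ is the line which it spans, and no two of
the $X(b)$ are proportional. So we can choose $b_r,b_{r-1},\dots,b_1\in
C$ in turn so that $Y\ne0$. Then $\tr(X(b_0)Y)$ is a nonzero polynomial
in $b_0$ of degree at most $2$. The sum $\sum b_i^{-1}$ vanishes for at
most one value of $b_0$. As $\#C\ge4$, some $b_0\in C$ makes
\eqref{eq:shift} nonzero.
\end{proof}

For the rest of Section 1, suppose that $x\ne0$ in $A$. Let $r\ge1$ be
maximal with $x^r\ne0$, and $a\ge0$ maximal with $\ell^ax^r\ne0$. Put
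\begin{equation}\label{eq:I}
  I=\ell^ax^rA.
\end{equation}
This ideal has order $\ell$, is contained in $xA$, and is killed by
$\fm_A$. The map $\cN_b(A)\to\cN_b(A/I)$ is surjective, by
\eqref{eq:param}. Its fibres are the orbits under translation of
\[
  \Theta_b=\{Z\in M_2(I):\tr Z=\tr(X(b)Z)=0\}.
\]
Define $\eps_b\colon\Theta_b\to I$ by $\eps_b(Z)=Z_{21}/X(b)_{21}$. It
is surjective, because $I\cdot X(b)\subset\Theta_b$.

Let $\Gamma$ act on $\CC[\cN_b(A)]$ by conjugation, and give the basis
element $X$ the degree $1+xX$. This is a Yetter--Drinfeld module, and
the braiding between such modules is \eqref{eq:move}. As $xI=0$,
translations by $\Theta_b$ preserve the grading and commute with
$\Gamma$. So for each character $\psi\colon I\to\CC^\times$, the
subspace
\[
  M_b^\psi\subset\CC[\cN_b(A)]
\]
on which $\Theta_b$ acts through $\psi\circ\eps_b$ is a
Yetter--Drinfeld module.

\begin{prop}\label{prop:vanishing}
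Suppose that $q$ has order at least $4$ modulo $\ell$, and that $x^k=0$
in $A$. Let $b_1,\dots,b_d\in\FF_\ell^\times$ form a multiset which is
invariant under multiplication by $q$. Then for $\psi\ne1$,
\[
  H_j\bigl(P_d,M_{b_1}^\psi\otimes\dots\otimes M_{b_d}^\psi\bigr)=0
  \qquad\text{for } j<\tfrac12\lfloor d/\ell k\rfloor.
\]
\end{prop}

\begin{proof}
Some colour occurs at least $d/\ell$ times, and then so does every
colour in its orbit $C$ under multiplication by $q$. Apply Lemma
\ref{lem:braid} to $C$ and $r$, obtaining colours $c_0,\dots,c_r$ and a
braid $\beta$. Since $x^{2r}=0$, the braid $\beta^{\ell^a}$ acts on
$\prod\cN_{c_i}(A)$ by $X_i\mapsto X_i+\ell^ax^rZ_i$. Since $\fm_AI=0$,
the added terms depend only on the colours. So this is translation by a
fixed element of $\prod\Theta_{c_i}$. By part (b) of the lemma, its
image under $\sum\eps_{c_i}$ is nonzero. Hence $\beta^{\ell^a}$ acts on
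$\bigotimes M_{c_i}^\psi$ by a scalar different from $1$, and
$H_0(P_{r+1},\bigotimes M_{c_i}^\psi)=0$.

As $r+1\le k$, we can reorder $b_1,\dots,b_d$ so that the sequence
$c_0,\dots,c_r$ appears in $\lfloor d/\ell k\rfloor$ disjoint intervals.
Now apply Theorem \ref{thm:vanishing}.
\end{proof}

\subsection{Hurwitz schemes and prime divisors}
\label{sec:hurwitz}

Let $\Conf_d$ be the scheme of monic separable polynomials of degree
$d$. Let $f$ be a point of $\Conf_d$ over an algebraically closed field
$\Omega$ of characteristic different from $\ell$. Write $\Delta_f$ for
the maximal pro-$\ell$ quotient of the fundamental group of
$\mathbb A^1_\Omega\smallsetminus\{f=0\}$. We use the base point at
infinity given by the field $\bigcup_n\Omega((T^{-1/\ell^n}))$. We need
the following standard facts; see \cite[Exp.~XIII]{SGA1}, and
\cite{LL24} for pointed Hurwitz schemes.
\begin{itemize}
\item The inertia groups in $\Delta_f$ above a root $z$ are conjugate,
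  and are canonically isomorphic to $\ZZ_\ell(1)$. If $g_z$ generates
  one of them, then $\Delta_f$ is the free pro-$\ell$ group on the
  $g_z$.
\item For a finite $\ell$-group $G$ there is a finite \'etale scheme
  $\Hur_G\to\Conf_d$ over $\ZZ[1/\ell]$, functorial in $G$, whose fibre
  at $f$ is $\Hom(\Delta_f,G)$. Specialisation between fibres is induced
  by isomorphisms of the groups $\Delta_f$ which respect inertia.
\item Over $\CC$, this covering is given by the Hurwitz action of the
  braid group on $G^d$.
\item If $f\in\Conf_d(\FF_q)$, then Frobenius sends
  $h\in\Hom(\Delta_f,G)$ to $g\mapsto h(\varphi^{-1}g\varphi)$. Here
  $\varphi$ raises the coefficients of a series in $T^{-1/\ell^n}$ to
  the $q$-th power.
\end{itemize}

Let $W$ be the ring of Witt vectors of $\overline\FF_q$. Fix an
embedding $W\subset\CC$, and hence a generator $\zeta$ of
$\ZZ_\ell(1)$ over $W$. Call an inertia generator \emph{normalised} if
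it corresponds to $\zeta$. Let $\cH_A$ be the open and closed subscheme
of $\Hur_{G_A}\otimes W$ defined by two conditions:
\begin{itemize}
\item for each root $z$, and normalised $g_z$, we have
  $h(g_z)\in\cN_{b_z}(A)$ for some $b_z$;
\item the multiset of colours $b_z$ is invariant under multiplication by
  $q$.
\end{itemize}
Let $\Phi$ be the composite of Frobenius with the automorphism induced
by conjugation by $D$ on $G_A$. It replaces a normalised local monodromy
$X$ by $q^{-1}DXD^{-1}$, so it divides the colours by $q$. Hence it
preserves the special fibre of $\cH_A$, and is the Frobenius of an
$\FF_q$-structure on it.

Put $\cH=\cH_{A/I}$. The subgroup $M_2(I)$ is central in $G_A$. So two
points $h,h'$ of $\cH_A$ with the same image in $\cH$ differ by a
homomorphism $h'-h\colon\Delta_f\to M_2(I)$. Define
\begin{equation}\label{eq:eps}
  \eps(h',h)=\sum_z\frac{(h'-h)(g_z)_{21}}{h(g_z)_{21}}\in I.
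\end{equation}
The denominators matter only modulo $\fm_A$. Each term is unchanged if
$g_z$ is replaced by any other inertia generator above $z$, or if $h$
and $h'$ are conjugated by a diagonal matrix. Therefore $\eps$ is
locally constant and invariant under $\Phi$. Let $\cH'$ be the quotient
of $\cH_A$ by the equivalence relation $\eps(h',h)=0$. Then
$\cH'\to\cH$ is an $I$-torsor, and $\Phi$ acts on its special fibre,
commuting with $I$.

For a prime $\fp$ of degree $d$, let $\cH(\fp)$ and $\cH'(\fp)$ be the
sets of points above $\fp\in\Conf_d(\FF_q)$ which are fixed by $\Phi$.

\begin{thm}\label{thm:count}
Suppose that $q$ has order at least $4$ modulo $\ell$, and that $x^k=0$
in $A$. Put $m=\lfloor d/\ell k\rfloor$. Then
\[
  \Bigl|\sum_{\deg\fp=d}\bigl(\#\cH'(\fp)-\#\cH(\fp)\bigr)\Bigr|
  \le d^{-1}(2\,\#A)^{2d}\,q^{d-m/4}.
\]
\end{thm}

\begin{proof}
Let $Y$ and $Y'$ be the pullbacks of $\cH$ and $\cH'$ to the space of
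ordered configurations. They are smooth of relative dimension $d$, and
the symmetric group $\mathfrak S_d$ acts freely on them. Put
\[
  V^j=H^j_c(Y'_{\overline\FF_q},\QQ_\ell)/H^j_c(Y_{\overline\FF_q},\QQ_\ell).
\]
Let $\sigma$ be a $d$-cycle. An ordered configuration fixed by
$\sigma\Phi$ consists of the roots of a prime of degree $d$, and each
such prime arises $d$ times. By the trace formula, the sum to be
estimated is therefore
\begin{equation}\label{eq:trace}
  d^{-1}\sum_j(-1)^j\tr(\sigma\Phi\mid V^j).
\end{equation}

The space of ordered configurations is the complement of a relative
normal crossings divisor in a smooth proper $W$-scheme. So a finite
\'etale cover of it has the same cohomology over $\overline\FF_q$ as
over $\CC$, compatibly with group actions \cite[\S7]{EVW16}. Over $\CC$
the base is a $K(P_d,1)$. The permutation representation of $P_d$ on a
fibre of $Y'$ is
\[
  \bigoplus_{(b_i)}\bigoplus_\psi M_{b_1}^\psi\otimes\dots\otimes M_{b_d}^\psi,
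\]
where $(b_i)$ runs over the tuples allowed in Proposition
\ref{prop:vanishing}. The terms with $\psi=1$ give the fibre of $Y$. By
that proposition and Poincar\'e duality, $V^j=0$ for $j>2d-m/2$. By
Deligne's theorem \cite{Del80}, all the eigenvalues of $\Phi$ on
$\bigoplus V^j$ thus have absolute value at most $q^{d-m/4}$.

The trace of $\sigma$ on an irreducible representation of $\mathfrak
S_d$ is $\pm1$ for the exterior powers of the standard representation of
dimension $d-1$, and is zero otherwise. Since $\Phi$ commutes with
$\mathfrak S_d$, the absolute value of \eqref{eq:trace} is at most
$d^{-1}\mu q^{d-m/4}$, where $\mu$ is the total multiplicity of these
exterior powers in $H^*(Y'(\CC),\QQ)$.

Now $\mu$ is the total dimension of the cohomology of $\cH'(\CC)$ with
coefficients in a local system of rank $2^{d-1}$. The space
$\Conf_d(\CC)$ has the homotopy type of a complex with $2^{d-1}$ cells.
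By \eqref{eq:param}, $\cH'$ covers it with degree at most $(\#A)^{2d}$.
So $\mu\le(2\,\#A)^{2d}$.
\end{proof}

\section{Eisenstein Hecke algebras of Drinfeld modular curves}

\subsection{Generalities on Drinfeld modular curves}
\label{sec:drinfeld}

Let $\fp$ be a prime of degree $d$, and $J_0(\fp)$ the Jacobian of
$X_0(\fp)$ over $\FF_q(T)$. Let $\TT$ be the ring of endomorphisms of
$J_0(\fp)$ generated by the Hecke operators $T_\fq$ for primes
$\fq\ne\fp$. The Eisenstein ideal $\fE$ is generated by the elements
$T_\fq-q^{\deg\fq}-1$.

Let $\pi$ be the fundamental group of
$\mathbb A^1_{\FF_q}\smallsetminus\{\fp\}$, $\pi^\geom$ its geometric
part, and $\chi\colon\pi\to\ZZ_\ell^\times$ the cyclotomic character.
Let $\varphi\in\pi$ be an arithmetic Frobenius element in a
decomposition group at $\infty$. Then $\varphi$ and $\pi^\geom$ generate
$\pi$ topologically. We use the following facts from
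\cite{Dri74,Gek86,GR96}; see also \cite{Pal05}.
\begin{itemize}
\item[(D1)] $\TT$ is reduced, and is finite and free over $\ZZ$. To each
  homomorphism $\lambda\colon\TT\to\overline\QQ_\ell$ is attached a
  continuous irreducible representation
  $\rho_\lambda\colon\pi\to\GL_2(\overline\QQ_\ell)$, occurring in the
  Tate module of $J_0(\fp)$. It has determinant $\chi$, and
  $\tr\rho_\lambda(\mathrm{Frob}_\fq)=\lambda(T_\fq)$.
\item[(D2)] $J_0(\fp)$ has toric reduction at $\fp$ and split toric
  reduction at $\infty$. So inertia at $\fp$ acts unipotently in
  $\rho_\lambda$, and $\rho_\lambda(\varphi)$ has eigenvalues $q$ and
  $1$.
\item[(D3)] The class of $(0)-(\infty)$ is killed by $\fE$. Its order is
  $(q^d-1)/(q-1)$ if $d$ is odd, and $(q^d-1)/(q^2-1)$ if $d$ is even.
\end{itemize}

From now on we assume that $\ell\nmid q(q^2-1)$, and that
$t=v_\ell(q^d-1)\ge1$. By (D3), $(\ell,\fE)$ is a maximal ideal of
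$\TT$. Let $\bT_\fp$ be the completion of $\TT$ at this ideal. It is
reduced, and finite and free over $\ZZ_\ell$, and $\bT_\fp/\fE\bT_\fp$
has $\ZZ/\ell^t$ as a quotient.

\subsection{An equation for the Hecke algebra}
\label{sec:equation}

Let $\Delta$ be the maximal pro-$\ell$ quotient of $\pi^\geom$. Choose a
generator $g_1\in\Delta$ of an inertia group above a root of $\fp$, and
put $g_i=\varphi^{i-1}g_1\varphi^{1-i}$ for $i\ge1$. Since Frobenius
permutes the roots cyclically, $g_1,\dots,g_d$ are inertia generators
above the $d$ roots. So they generate $\Delta$ freely. Also
\begin{equation}\label{eq:relation}
  g_{d+1}=w\,g_1^{q^d}w^{-1}
\end{equation}
for some $w\in\Delta$. Define a continuous homomorphism
$\rho_x\colon\Delta\to\SL_2(R)$ by
\[
  \rho_x(g_i)=1+xD^{i-1}X(1)D^{1-i}\qquad(1\le i\le d),
\]
and put
\begin{equation}\label{eq:E}
  E(x)=D^dX(1)D^{-d}-q^d\rho_x(w)X(1)\rho_x(w)^{-1},\qquad
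  F_\fp(x)=E(x)_{21}.
\end{equation}
Then $F_\fp(0)=q^d-q^{-d}$ has valuation $t$. By \eqref{eq:relation},
\begin{equation}\label{eq:defect}
  D\rho_x(g_d)D^{-1}-\rho_x(g_{d+1})=xE(x).
\end{equation}

Let $L/\QQ_\ell$ be a finite extension over which all the
$\rho_\lambda$ are defined. Write $\cO$ for its ring of integers and
$\fn$ for the maximal ideal.

\begin{lem}\label{lem:lattice}
Let $\lambda\colon\bT_\fp\to\cO$ be a homomorphism of
$\ZZ_\ell$-algebras. There is a nonzero $\xi=\xi_\lambda\in\fn$ and a
basis in which $\rho_\lambda(\varphi)=D$ and the restriction of
$\rho_\lambda$ to $\pi^\geom$ is the specialisation of $\rho_x$ at
$x=\xi$. Moreover $E(\xi)=0$.
\end{lem}

\begin{proof}
By (D2) we can choose a basis with $\rho_\lambda(\varphi)=D$. For
$g\in\pi^\geom$ write
$\rho_\lambda(g)=\left(\begin{smallmatrix}a(g)&b(g)\\c(g)&e(g)\end{smallmatrix}\right)$.
By Chebotarev's theorem, $\tr\rho_\lambda\equiv1+\chi$ modulo $\fn$.
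Apply this to $g$ and to $\varphi g$. Since $q\not\equiv1$, we find that
$a(g)$ and $e(g)$ lie in $1+\fn$.

Let $\mathfrak b$ be the $\cO$-submodule of $L$ generated by the
$b(g)$. It is bounded, by compactness, and nonzero, by irreducibility.
Since $b(gg')=a(g)b(g')+b(g)e(g')$, the map $b$ induces a nonzero
homomorphism $\Delta\to\mathfrak b/\fn\mathfrak b$. Its value at $g_i$
is $q^{i-1}$ times its value at $g_1$, so the latter is nonzero. Thus,
if we lift $g_1$ to an element $\tilde g_1$ of an inertia group in
$\pi^\geom$, then $b(\tilde g_1)$ generates $\mathfrak b$. In the same
way $c(\tilde g_1)$ is nonzero and divides every $c(g)$.

By (D2), $\rho_\lambda(\tilde g_1)-1$ is nilpotent. Its diagonal entries
are $-\xi$ and $\xi$ for some $\xi\in\fn$, and
$\xi^2=-b(\tilde g_1)c(\tilde g_1)\ne0$. After conjugating by a diagonal
matrix we have $\rho_\lambda(\tilde g_1)=1+\xi X(1)$. All the $b(g)$ and
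$c(g)$ now lie in $\xi\cO$, so $\rho_\lambda(\pi^\geom)$ is contained in
the pro-$\ell$ group $1+M_2(\fn)$. Hence the restriction of
$\rho_\lambda$ to $\pi^\geom$ factors through $\Delta$, and it takes the
required values on $g_1,\dots,g_d$. Finally, \eqref{eq:defect} gives
$\xi E(\xi)=0$.
\end{proof}

\begin{thm}\label{thm:equation}\mbox{}
\begin{enumerate}[\upshape (a)]
\item There is an isomorphism $R/(F_\fp)\simeq\bT_\fp$, under which $x$
  generates the Eisenstein ideal.
\item Every entry of $E(x)$ is divisible by $F_\fp$.
\end{enumerate}
\end{thm}

\begin{proof}
Identify $\bT_\fp$ with a closed subring of $\prod_\lambda\cO$, and
define $\theta\colon R\to\prod_\lambda\cO$ by
$\theta(x)=(\xi_\lambda)$. For $g\in\pi$ put
$\tau(g)=(\tr\rho_\lambda(g))_\lambda$. By Chebotarev's theorem,
$\tau(g)-1-\chi(g)$ lies in $\fE\bT_\fp$. Since
\[
  \tau(\varphi\tilde g_1)=q+1+(1-q)\theta(x),
\]
we have $\theta(x)\in\fE\bT_\fp$. Conversely, write
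$\mathrm{Frob}_\fq=g\varphi^n$ with $g\in\pi^\geom$ and $n=\deg\fq$.
Then
\[
  T_\fq=\theta\bigl(\tr(\rho_x(g)D^n)\bigr)\in q^n+1+\theta(xR).
\]
So $\theta$ maps $R$ onto $\bT_\fp$, and maps $xR$ onto $\fE\bT_\fp$.

As $\bT_\fp$ is finite and free over $\ZZ_\ell$, the kernel of $\theta$
is generated by a distinguished polynomial $P$. By Lemma
\ref{lem:lattice}, $P$ divides every entry of $E(x)$, and in particular
divides $F_\fp$. On the other hand
$\ZZ_\ell/(P(0))=\bT_\fp/\fE\bT_\fp$, so
$v_\ell(P(0))\ge t=v_\ell(F_\fp(0))$. Hence $F_\fp/P$ is a unit of $R$,
which proves both assertions.
\end{proof}

The next result needs no hypothesis on the size of $q$.

\begin{cor}\label{cor:unbounded}
Suppose that a root of $\fp$ generates $\FF_{q^d}^\times$. Then for
every $n\ge0$ the polynomial $\fp_n=\fp(T^{\ell^n})$ is prime, and
$\bT_{\fp_n}$ has rank at least $n+1$.
\end{cor}

\begin{proof}
Let $z$ be a root of $\fp$. It is not an $\ell$-th power in
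$\FF_{q^d}$, and $\ell$ is odd. So $T^{\ell^n}-z$ is irreducible over
$\FF_{q^d}$, and $\fp_n$ is prime. Since $\bT_\fp\ne0$, it is enough to
show that the rank increases from $\fp_n$ to $\fp_{n+1}$.

The map $T\mapsto T^\ell$ induces a homomorphism from the fundamental
group for $\fp_{n+1}$ to that for $\fp_n$. The map fixes $\infty$ and is
\'etale at the roots of $\fp_{n+1}$. So we may choose the elements
$\varphi$ and $g_1$ for $\fp_n$ to be the images of those for
$\fp_{n+1}$; then the same holds for all the $g_i$. Let $\rho_\lambda$
be as in Lemma \ref{lem:lattice} for $\fp_n$. Its pullback sends
$\varphi$ to $D$ and $g_i$ to $1+\xi_\lambda D^{i-1}X(1)D^{1-i}$, for
every $i$. By \eqref{eq:defect} for $\fp_{n+1}$, it follows that
$F_{\fp_{n+1}}(\xi_\lambda)=0$.

The $\xi_\lambda$ are all the roots of $F_{\fp_n}$, and they are simple
because $\bT_{\fp_n}$ is reduced. So $F_{\fp_n}$ divides
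$F_{\fp_{n+1}}$, and $\bT_{\fp_n}$ is a quotient of $\bT_{\fp_{n+1}}$.
The constant terms have valuations $t+n$ and $t+n+1$, so it is a proper
quotient. Both rings are free over $\ZZ_\ell$, and hence their ranks
differ.
\end{proof}

\subsection{Moments}
\label{sec:moments}

For $F\in R$ define
\[
  n_A(F)=\#\{y\in A^\times:F(xy)=0\text{ in }A\}.
\]
Let $\mathbf F_t=\ell^t+\sum_{i\ge1}a_ix^i$ be the random power series
whose coefficients $a_i$ are independent and Haar distributed in
$\ZZ_\ell$. For each $y\in A^\times$, the element $\mathbf F_t(xy)$ is
uniformly distributed in $\ell^t+xA$. So the expected value of
$n_A(\mathbf F_t)$ is
\begin{equation}\label{eq:model}
  \nu_t(A)=\begin{cases}
    \#(A/xA)^\times&\text{if $\ell^t\in xA$,}\\
    0&\text{otherwise.}
  \end{cases}
\end{equation}

\begin{lem}\label{lem:points}
Suppose that $x\ne0$ in $A$, and let $I$, $\cH$ and $\cH'$ be as in
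\textup{\S\S\ref{sec:nilpotent}--\ref{sec:hurwitz}}. Form $F_\fp$ using
a lift of the automorphism $\varphi$ of \textup{\S\ref{sec:hurwitz}} and
a normalised $g_1$. Then
\[
  \#\cH(\fp)=\#\fm_{A/I}\cdot n_{A/I}(F_\fp),\qquad
  \#\cH'(\fp)=\#\fm_{A/I}\cdot n_A(F_\fp).
\]
\end{lem}

\begin{proof}
For $y,u\in A^\times$ with $uy\equiv1$ modulo $\fm_A$, define
$h=h_{y,u}\colon\Delta\to G_A$ by
\[
  h(g_i)=D^{i-1}X_{y,u}D^{1-i}\qquad(1\le i\le d).
\]
The generator $g_i$ corresponds to $\zeta^{q^{i-1}}$. So the colour of
$h$ at the $i$-th root is the residue of $yq^{1-i}$. Since
$q^d\equiv1\pmod\ell$, $h$ is a point of $\cH_A$. The homomorphism
$1+xh$ is the conjugate by $\diag(u,1)$ of the specialisation
$\rho_{xy}$. Now $(\Phi h)(g_{i+1})=Dh(g_i)D^{-1}$. So by
\eqref{eq:relation} and \eqref{eq:E},
\begin{equation}\label{eq:difference}
  (\Phi h)(g_{i+1})-h(g_{i+1})=\begin{cases}
    0&\text{if $1\le i<d$,}\\
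    y\cdot\diag(u,1)\,E(xy)\,\diag(u,1)^{-1}&\text{if $i=d$.}
  \end{cases}
\end{equation}
The elements $g_2,\dots,g_{d+1}$ are inertia generators above the $d$
roots, and so generate $\Delta$. By Theorem \ref{thm:equation}(b),
$h_{y,u}$ is therefore fixed by $\Phi$ if and only if $F_\fp(xy)=0$.
Conversely, a fixed point above $\fp$ satisfies
$h(g_{i+1})=Dh(g_i)D^{-1}$, so it equals $h_{y,u}$ for a unique pair
$(y,u)$. Applying this with $A/I$ in place of $A$ gives the first
formula.

Take a point of $\cH(\fp)$, and lift it to a point $h=h_{y,u}$ of
$\cH_A$. Then $F_\fp(xy)\in I$. On the fibre of $\cH'$ above the given
point, $\Phi$ acts as translation by $\eps(\Phi h,h)$. By \eqref{eq:eps}
and \eqref{eq:difference}, this is a unit multiple of $F_\fp(xy)$. So
the fibre contains $\ell$ fixed points if $F_\fp(xy)=0$ in $A$, and none
otherwise. Since $xI=0$, the product $xy$ is the same for all $\ell$
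lifts $y$ of a unit of $A/I$. This gives the second formula.
\end{proof}

We keep these choices of $\varphi$ and $g_1$ from now on.

\begin{prop}\label{prop:moments}
Let $A$ be a nonzero quotient of $R/\fm^k$. Suppose that $q$ has order
at least $4$ modulo $\ell$, that $q\ge\ell^{64\ell k^3}$, and that
$d\ge\ell k$. Then the average of $n_A(F_\fp)$ over the primes of degree
$d$ is
\[
  \nu_t(A)+O_{\ell,k}\bigl(q^{-d/(16\ell k)}\bigr).
\]
\end{prop}

\begin{proof}
If $x=0$ in $A$, then $n_A(F_\fp)=\nu_t(A)$ for every $\fp$, because
$F_\fp(0)$ has valuation $t$. Otherwise take $I$ as in \eqref{eq:I}.
Since $I\subset xA$, we have $\nu_t(A)=\nu_t(A/I)$. There are at least
$q^d/2d$ primes of degree $d$. So by Theorem \ref{thm:count} and Lemma
\ref{lem:points}, the averages of $n_A(F_\fp)$ and $n_{A/I}(F_\fp)$
differ by at most
\[
  2\,(2\,\#A)^{2d}\,q^{-\lfloor d/\ell k\rfloor/4}.
\]
Here $\lfloor d/\ell k\rfloor\ge d/(2\ell k)$. Also
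$2\,\#A\le\ell^{2k^2}$, so that $(2\,\#A)^{2d}\le q^{d/(16\ell k)}$. The
difference is thus at most $2q^{-d/(16\ell k)}$, and the result follows
by induction on $\#A$.
\end{proof}

\subsection{The distribution of $\bT_\fp$}
\label{sec:distribution}

By a \emph{pair} we mean a $\ZZ_\ell$-algebra together with an ideal. We
regard a quotient of $R$ as a pair by means of the ideal generated by
$x$, and a quotient of $\bT_\fp$ as a pair by means of the ideal
generated by $\fE$.

\begin{thm}\label{thm:main}
Let $\ell\ge5$ be prime and $k\ge1$. Let $q\ge\ell^{64\ell k^3}$ be a
prime power of order at least $4$ modulo $\ell$. Let $d\ge\ell k$, and
suppose that $t=v_\ell(q^d-1)\ge1$. Then for every nonzero quotient $A$
of $R/\fm^k$,
\[
  \frac{\#\{\fp:\deg\fp=d,\ \bT_\fp/(\ell,\fE)^k\simeq A\}}{\#\{\fp:\deg\fp=d\}}
  =\mathrm{Prob}\bigl(R/(\mathbf F_t,\fm^k)\simeq A\bigr)
  +O_{\ell,k}\bigl(q^{-d/(16\ell k)}\bigr),
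\]
where the isomorphisms are isomorphisms of pairs.
\end{thm}

\begin{proof}
Let $\mathcal A$ be the finite set of isomorphism classes of pairs which
are nonzero quotients of $R/\fm^k$. For $A,B\in\mathcal A$, let
$s(B,A)$ be the number of surjections $B\to A$ which carry $xB$ onto
$xA$. If $s(B,A)\ne0$, then either $\#B>\#A$ or $B\simeq A$. Also
$s(A,A)\ne0$. So the matrix $(s(B,A))$ is invertible.

The generators of the ideal $xA$ are the elements $xy$ with
$y\in A^\times$, and each of them generates $A$ as a
$\ZZ_\ell$-algebra. Hence for every nonunit $F\in R$,
\[
  n_A(F)=\#\{y\in A^\times:xy=x\}\cdot s\bigl(R/(F,\fm^k),A\bigr).
\]
Inverting the matrix, we see that the indicator function of the
condition $R/(F,\fm^k)\simeq A$ is a linear combination of the functions
$n_B(F)$, for $B\in\mathcal A$. The coefficients depend only on $\ell$,
$k$ and $A$. The theorem now follows from Theorem \ref{thm:equation}(a),
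Proposition \ref{prop:moments} and \eqref{eq:model}.
\end{proof}

We note what such an isomorphism says about equations. An isomorphism of
pairs $R/(F,\fm^k)\simeq R/(F_1,\fm^k)$ is induced by a substitution
$x\mapsto xy$ with $y\in R^\times$. Generators of a principal ideal in a
local ring differ by a unit. So for some $u\in R^\times$,
\begin{equation}\label{eq:congruence}
  u\,F(xy)\equiv F_1(x)\pmod{\fm^k}.
\end{equation}
The \emph{Newton polygon} of $\bT_\fp$ is that of the distinguished
polynomial associated to $F_\fp$. It records the valuations of the roots
of $F_\fp$, so it is unchanged by the operations in
\eqref{eq:congruence}.

\begin{cor}\label{cor:rank}
Let $r\ge1$, and let $q$ have order at least $4$ modulo $\ell$.
\begin{enumerate}[\upshape (a)]
\item Suppose that $q\ge\ell^{64\ell(r+1)^3}$. Then as $d\to\infty$
  through the integers with $q^d\equiv1\pmod\ell$,
  \[
    \frac{\#\{\fp:\deg\fp=d,\ \rank\bT_\fp=r\}}{\#\{\fp:\deg\fp=d\}}
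    \longrightarrow\frac{\ell-1}{\ell^r}.
  \]
\item Let $t\ge1$, and suppose that $q\ge\ell^{64\ell(r+t+1)^3}$. Fix a
  polygon with endpoints $(0,t)$ and $(r,0)$. Then as $d\to\infty$
  through the integers with $v_\ell(q^d-1)=t$, the proportion of primes
  of degree $d$ for which $\bT_\fp$ has this Newton polygon tends to the
  probability that $\mathbf F_t$ has it.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The rank of $\bT_\fp$ is $r$ if and only if
$R/(F_\fp,\ell,\fm^{r+1})$ has dimension $r$ over $\FF_\ell$. For
$\mathbf F_t$, the same condition says that $\ell$ divides
$a_1,\dots,a_{r-1}$ but not $a_r$. Apply Theorem \ref{thm:main} with
$k=r+1$.

(b) Whether a series has the given polygon depends only on its
coefficients of $1,x,\dots,x^r$ modulo $\ell^{t+1}$. By
\eqref{eq:congruence}, we may apply Theorem \ref{thm:main} with
$k=r+t+1$.
\end{proof}

Finally, the properties of $\bT_\fp$ found in \S\ref{sec:drinfeld} and
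Theorem \ref{thm:equation}(a) are the only restrictions on its
isomorphism class.

\begin{cor}\label{cor:occurs}
Let $P\in\ZZ_\ell[x]$ be a separable distinguished polynomial with
$v_\ell(P(0))=t$, where $1\le t<\infty$. Let $q$ have order at least $4$
modulo $\ell$, and be large enough in terms of $\ell$ and $P$. Then as
$d\to\infty$ through the integers with $v_\ell(q^d-1)=t$, the proportion
of primes of degree $d$ for which $\bT_\fp\simeq R/(P)$ as pairs tends
to $\mathrm{Prob}\bigl(R/(\mathbf F_t)\simeq R/(P)\bigr)$. This
probability is positive.
\end{cor}

\begin{proof}
In $R_0=R/(P)$, both $x$ and the derivative $P'(x)$ divide a power of
$\ell$. So we can choose $k>\deg P$ with
$\fm^{k-1}R_0\subset xP'(x)^2\fm R_0$. Suppose that $F\equiv P$ modulo
$\fm^k$. Then in $R_0$ the element $F'(x)$ is a unit multiple of
$P'(x)$, and $F(x)\in xF'(x)^2\fm R_0$. By Hensel's lemma, $F$ has a
root in $x+x\fm R_0$. This root defines a surjection of pairs
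$R/(F)\to R_0$. It is an isomorphism, because both rings are free of
rank $\deg P$ over $\ZZ_\ell$.

By \eqref{eq:congruence}, it follows that for any $F$ we have
$R/(F)\simeq R_0$ if and only if $R/(F,\fm^k)\simeq R_0/\fm^kR_0$. So
Theorem \ref{thm:main} gives the limit. It is positive because, with
positive probability, $\mathbf F_t$ is congruent modulo $\fm^k$ to the
unit multiple $\ell^tP/P(0)$ of $P$.
\end{proof}

\begin{thebibliography}{BFMWZ}

\bibitem[BFMWZ]{BFMWZ} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel and
M. Zaremsky, \emph{The braided Thompson's groups are of type
$F_\infty$}, J. Reine Angew. Math. \textbf{718} (2016).

\bibitem[CE05]{CE05} F. Calegari and M. Emerton, \emph{On the
ramification of Hecke algebras at Eisenstein primes}, Invent. Math.
\textbf{160} (2005).

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II},
Publ. Math. IH\'ES \textbf{52} (1980).

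\bibitem[Dri74]{Dri74} V. G. Drinfeld, \emph{Elliptic modules}, Mat. Sb.
\textbf{94} (1974).

\bibitem[ES26]{ES26} J. Ellenberg and M. Shusterman, \emph{Averages of
arithmetic functions over conductors of function fields},
arXiv:2601.01242.

\bibitem[EVW16]{EVW16} J. Ellenberg, A. Venkatesh and C. Westerland,
\emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra
conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping
class groups}, Princeton University Press, 2012.

\bibitem[Gek86]{Gek86} E.-U. Gekeler, \emph{\"Uber Drinfeld'sche
Modulkurven vom Hecke-Typ}, Compositio Math. \textbf{57} (1986).

\bibitem[GR96]{GR96} E.-U. Gekeler and M. Reversat, \emph{Jacobians of
Drinfeld modular curves}, J. Reine Angew. Math. \textbf{476} (1996).

\bibitem[JRS]{JRS} B. W. Jordan, K. A. Ribet and A. J. Scholl,
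\emph{Modular curves and N\'eron models of generalized Jacobians}, arXiv
preprint, 2022.

\bibitem[LL24]{LL24} A. Landesman and I. Levy, \emph{The Cohen--Lenstra
moments over function fields via the stable homology of non-splitting
Hurwitz spaces}, arXiv:2410.22210.

\bibitem[LMP26]{LMP26} J. Lang, K. M\"uller and B. Palvannan, \emph{A
new perspective on the rank of Mazur's Eisenstein Hecke algebra},
arXiv:2605.04195.

\bibitem[Lec21]{Lec21} E. Lecouturier, \emph{Higher Eisenstein elements,
higher Eichler formulas and rank of Hecke algebras}, Invent. Math.
\textbf{223} (2021).

\bibitem[Ma26]{Ma26} Z. Y. Ma, \emph{Optimal homological vanishing:
cancellation of character sums and Patterson's conjecture over
$\FF_q[t]$}, arXiv:2606.26440.

\bibitem[Maz77]{Maz77} B. Mazur, \emph{Modular curves and the Eisenstein
ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem[Mer96]{Mer96} L. Merel, \emph{L'accouplement de Weil entre le
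sous-groupe de Shimura et le sous-groupe cuspidal de $J_0(p)$}, J. Reine
Angew. Math. \textbf{477} (1996).

\bibitem[P\'al05]{Pal05} A. P\'al, \emph{On the torsion of the
Mordell--Weil group of the Jacobian of Drinfeld modular curves}, Doc.
Math. \textbf{10} (2005).

\bibitem[P\'al07]{Pal07} A. P\'al, \emph{On the Eisenstein ideal of
Drinfeld modular curves}, arXiv:0710.3569.

\bibitem[Rib76]{Rib76} K. A. Ribet, \emph{A modular construction of
unramified $p$-extensions of $\QQ(\mu_p)$}, Invent. Math. \textbf{34}
(1976).

\bibitem[SW26]{SW26} W. Sawin and M. M. Wood, \emph{Distributions of
unramified extensions of global fields}, arXiv:2602.21032.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et
groupe fondamental}, Lecture Notes in Math. \textbf{224}, Springer,
1971.

\bibitem[SkW21]{SkW21} R. Skipper and X. Wu, \emph{Finiteness properties
for relatives of braided Higman--Thompson groups}, arXiv:2103.14589.

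\bibitem[WWE20]{WWE20} P. Wake and C. Wang-Erickson, \emph{The rank of
Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020).

\end{thebibliography}

\end{document}
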